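# The Cheeger–Gromov rationality conjectures for groups with bounded torsion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cheeger and Gromov conjectured that geometric signatures and limiting eta invariants are rational under bounded covering geometry. Rong proved this in dimensions four and three, respectively. We prove both conjectures in all dimensions when the covering group has bounded torsion. In particular, every complete oriented finite-volume $4k$-manifold with $-1\le\sec\le0$ has rational geometric signature. We also show that the analogous statement for bounded covering geometry fails for every Pontryagin number that is not a multiple of the signature.

## 1. Introduction

Let $M^{4k}$ be complete and oriented, with $|\sec|\le1$ and finite volume. Its *geometric signature* is the integral $\int_M L$ of the Hirzebruch form. We say that $M$ has *bounded covering geometry at infinity, with group $\Gamma$*, if the complement of a compact set has a normal $\Gamma$-covering whose injectivity radius is bounded below over the complement of a larger compact set.

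Cheeger and Gromov [CG1, CG2] identified $\int_ML$ with an $L^2$-signature in this situation. They also showed that the eta invariants of a closed $(4k-1)$-manifold converge along any volume collapse with bounded covering geometry. They conjectured that both numbers are rational; see [R3, §1d].

**Previous results.** Rong proved the conjecture on eta invariants in dimension three [R1] and the conjecture on signatures in dimension four [R2]. He uses three-manifold topology to obtain injective F-structures. In higher dimensions, Cheeger and Rong obtained injective F-structures when the group is torsion-free and the diameter stays bounded [CR]. Weinberger proved an analogue for finite-dimensional representations and homologically trivial finite group actions [W]. These are the strongest results I know.

**New results.** A group has *bounded torsion* if the orders of its torsion elements are bounded.

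**Theorem A.** *Let $M^{4k}$ be complete and oriented, with $|\sec|\le1$, finite volume, and bounded covering geometry at infinity with a group of bounded torsion. Then $\int_ML\in\mathbb Q$.*

**Theorem B.** *Let $N^{4k-1}$ be closed and oriented, with a normal covering whose group has bounded torsion. Let $g_j$ be metrics with $|\sec|\le1$ and volume tending to zero, whose lifts have injectivity radii uniformly bounded below. Then $\lim\eta(N,g_j)\in\mathbb Q$.*

There is no assumption on the diameter, and $M$ may have infinite topological type. The covering hypothesis of Theorem A is automatic if $-1\le\sec\le0$. I do not treat groups with unbounded torsion; Rong's theorems for $k=1$ have no such restriction.

Both theorems follow from a statement about the metric-independent invariant $\rho^{(2)}=\eta^{(2)}-\eta$. An *essential circle system*, defined in §2, is a family of commuting local circle actions whose orbits have infinite order in the covering group. The tori they generate need not act locally freely, and their fundamental groups need not inject.

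**Theorem C.** *If a normal covering of a closed oriented manifold $N^{4k-1}$, with arbitrary group, carries an essential circle system, then $\rho^{(2)}(N)\in\mathbb Q$.*

Without a circle system, $\rho^{(2)}$ can be irrational even for the group $\mathbb Z$ [COT]. Finally, the signature is the only Pontryagin number for which Theorem A holds.

**Theorem D.** *Let $P$ be a rational Pontryagin polynomial of degree $4k$ that is not a multiple of $L_k$. There is a manifold $M^{4k}$ with free fundamental group on which $\int_MP$ takes every real value, among complete finite-volume metrics whose universal covers have bounded geometry.*

**Method.** The outline parallels that of Bucher, Burger and Iozzi [BBI]. They show that the normalized volume of a representation is congruent modulo $\mathbb Z$ to a secondary invariant of the cusps. They then control that invariant by diagonalizing the abelian cusp groups and working with rotation numbers.

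Here the secondary invariant is $\rho^{(2)}$, the representation is the regular one, and integrality comes from an index theorem rather than a bounded Euler class. We deform the rotation numbers of the circles away from zero (§3). We show that a multiple of the deformed bundle comes from a bundle of finite rank (§4). We then show that the deformation changes the index by an arbitrarily small amount (§5).

Three ideas are borrowed: localizing an index by holonomy along torus orbits [FFY], comparing ordinary bundles with bundles over a II$_1$ factor [APS, AAS], and constructing equivariant bundles cell by cell [LO].

## 2. Circle systems and their nerve

Let $\tilde N\to N$ be a normal $\Gamma$-covering, not necessarily connected. An **essential circle system** is a locally finite $\Gamma$-equivariant family $(U_i,\varphi_i,g_i,r_i)$, indexed by a $\Gamma$-set $I$, with the following properties.

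1. $\varphi_i$ is a smooth flow on the open set $U_i\subset\tilde N$. Its time-one map is an element $g_i\in\Gamma$ of infinite order. The smooth function $r_i\ge0$ on $\tilde N$ is supported in $U_i$.
2. If $U_i\cap U_j\ne\emptyset$, then $g_i$ fixes the index $j$. The flow $\varphi_i$ preserves $U_i\cap U_j$ and $r_j|_{U_i}$, and commutes with $\varphi_j$ on the intersection.
3. The sets $\{r_i>3\}$ cover $\tilde N$.

In property 2, $g_i$ and $g_j$ commute. For $\sigma\subset I$, write $\langle\sigma\rangle$ for the group generated by the $g_i$ with $i\in\sigma$.

We now begin the proof of Theorem C. Enlarging $\Gamma$ does not change $\rho^{(2)}$, and every group embeds in an acyclic group. As in [CW], after replacing $N$ by several copies, we may therefore assume that $N=\partial W$ with $W$ compact and oriented, and that the covering extends to $\tilde W$. Extend the system over a collar, multiplying the $r_i$ by a cutoff. Properties 1 and 2 then hold on $\tilde W$.

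For $x\in\tilde W$ put
$$\sigma(x)=\{i:r_i(x)\ge2\},\qquad \beta(x)=\{i:r_i(x)\ge1\}.$$
Let $O_x$ be the orbit of $x$ under the flows in $\sigma(x)$. Every $r_j$ is constant on $O_x$. The group $\langle\sigma(x)\rangle$ acts cocompactly on $O_x$, so it is a normal subgroup of finite index in the stabilizer $\Gamma_x$ of $O_x$.

Saturate a small ball about $x$ under $\Gamma_x$ and these flows, and call the result $P_x$. If the ball is small enough, then:

- $\gamma P_x\cap P_x=\emptyset$ for $\gamma\notin\Gamma_x$, by properness;
- every strict inequality between an $r_j$ and one of $0,1,2,3$ that holds at $x$ holds on $P_x$.

Averaging a bump function over the torus acting on $P_x/\langle\sigma(x)\rangle$, and over $\Gamma_x/\langle\sigma(x)\rangle$, gives an invariant bump function on $P_x$. It descends to $W$. Choose finitely many of these functions, $y_1,\dots,y_m$, whose positivity sets cover $W$.

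Let $X$ be the nerve of the family of all translates $P_v$ of the chosen sets. Each vertex $v$ has data $\sigma(v),\beta(v),\Gamma_v$. The action of $\Gamma$ on $X$ is cocompact, and the stabilizer $\Gamma_s$ of a simplex $s$ fixes it pointwise. Put
$$\sigma(s)=\bigcup_{v\in s}\sigma(v),\qquad\beta(s)=\bigcap_{v\in s}\beta(v).$$
The choice of the $P_x$ gives, for a face $s'\subset s$,
$$\sigma(s')\subset\sigma(s)\subset\beta(s)\subset\beta(s').\tag{1}$$
The groups
$$\Lambda^0_s=\bigcap_{v\in s}\langle\sigma(v)\rangle\ \subset\ \Lambda_s=\Gamma_s\cap\langle\beta(s)\rangle$$
are abelian, normal and of finite index in $\Gamma_s$. Also $\Lambda_s\subset\Lambda_{s'}$.

By Sard's theorem, choose $c_a>0$ so that the sets $\{y_a>c_a\}$ cover $W$ and the hypersurfaces $N\cap\{y_a=c_a\}$ have normal crossings. Choose $\varepsilon>0$, compatible collars $\{|y_a-c_a|<2\varepsilon\}$ in $N$, and a metric $g$ on $N$ that is a product in the coordinates $y_a$ on these collars and their intersections.

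Let $h_a$ be a smooth nondecreasing function of $y_a$ that vanishes exactly for $y_a\le c_a$ and equals $1$ for $y_a\ge c_a+\varepsilon$. The functions $h_a/\sum_bh_b$ lift to a partition of unity $\chi_v$ subordinate to the $P_v$. This defines an equivariant map
$$f:\tilde W\to X.$$
We make $f$ constant in the normal direction near the boundary.

If $P_v$ meets $\tilde N$, property 3 gives an index $i=i(v)$ with $r_i>2$ on $P_v$. Every $P_w$ meeting $P_v$ then has $i\in\sigma(w)$. Consequently,
$$\varphi_{i(v)}\text{ preserves } f\text{ and all the }h_a\text{ on }P_v\cap\tilde N.\tag{2}$$

Bundles, connections and forms on $X$ will be smooth on each closed simplex. Such data extend locally to smooth data in the barycentric coordinates, so their pullbacks by $f$ are smooth. A *rational form* is a polynomial differential form with rational coefficients. We use the de Rham theorem and the extension property from the boundary of a cell, for both rational and smooth forms.

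## 3. Moving the rotation numbers

Embed the group von Neumann algebra of $\Gamma$, preserving the trace, in a II$_1$ factor $(\mathcal M,\operatorname{tr})$. An *$\mathcal M$-bundle* is a bundle of finitely generated projective right Hilbert $\mathcal M$-modules.

Write $e(x)=\exp(2\pi\mathrm i x)$. Define $\Theta_i\in\mathcal M$ by $g_i=e(\Theta_i)$ and $0\le\Theta_i\le1$. This determines $\Theta_i$, because the spectral measure of $g_i$ has no atoms.

Let $\beta\subset I$ be finite, with the $g_i$, $i\in\beta$, commuting. Their joint spectral measure is Haar measure on the dual group of $\langle\beta\rangle$, a closed subgroup of $(\mathbb R/\mathbb Z)^\beta$. Remove the null set where some coordinate vanishes. What remains is a finite union of parallel, relatively open, convex rational polytopes in $(0,1)^\beta$. We call them the *chambers* of $\beta$.

Each chamber $C$ has a nonzero spectral projection $p_C$. Let $\mathcal D_\beta$ be the rational span of the $p_C$, and let $\mathcal A_\beta$ be the commutative $\mathbb Q$-algebra generated by $\mathcal D_\beta$ and the $\Theta_i$, $i\in\beta$. Both increase with $\beta$. A rational polynomial has rational integral over a rational polytope, so
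$$\operatorname{tr}(\mathcal A_\beta)\subset\mathbb Q.\tag{3}$$

For a vertex $v$ and $i\in\sigma(v)$, put $\bar\Theta_i^v=\sum_Cc_i(C)p_C$. The sum is over the chambers of $\sigma(v)$, and $c(C)$ is the barycentre of $C$. The rule
$$g_i\longmapsto\bar\Theta_i^v-\Theta_i$$
defines a $\Gamma_v$-equivariant homomorphism $\langle\sigma(v)\rangle\to\mathcal A_{\sigma(v)}$. Indeed, if $\prod g_i^{n_i}=1$, then $\sum n_i\Theta_i$ is constant on each chamber.

The subgroup $\langle\sigma(v)\rangle$ has finite index and the coefficients form a $\mathbb Q$-vector space. Hence this homomorphism extends to a cocycle on $\Gamma_v$. Using coset representatives, we obtain elements $a(\gamma,v)\in\mathcal A_{\sigma(v)}$, for all $\gamma\in\Gamma$, such that
$$a(\gamma\gamma',v)=\gamma'^{-1}a(\gamma,\gamma'v)\gamma'+a(\gamma',v),\qquad a(g_i,v)=\bar\Theta_i^v-\Theta_i\quad(i\in\sigma(v)).$$
For $b=\sum b_vv\in X$, put $a(\gamma,b)=\sum b_va(\gamma,v)$. For $0\le t\le1$, let $V_t=X\times\mathcal M$ with the unitary action
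$$\gamma(b,\xi)=\big(\gamma b,\ \gamma\,e(t\,a(\gamma,b))\,\xi\big).$$
Thus $V_0$ is given by the regular representation. We write $V=V_1$.

Suppose that $i\in\sigma(v)$ for every vertex $v$ of $s$. Over $b\in s$, the element $g_i$ acts on $V_t$ by $e\big((1-t)\Theta_i+t\sum b_v\bar\Theta_i^v\big)$. There are only finitely many barycentres up to the action of $\Gamma$. So there is $c>0$ such that this action satisfies
$$\|(g_i-1)\xi\|\ge ct\|\xi\|.\tag{4}$$

The **blocks** of $s$ are the chambers of $\beta(s)$. They give a decomposition $V|_s=\bigoplus_CV_C$, where $V_C=p_CV$. This decomposition becomes finer on faces, and $\Gamma$ permutes the blocks.

**Lemma 1.** *Each $\lambda\in\Lambda_s$ acts on $V_C$ by a scalar $e(h)$, where $h$ is a rational affine function on $s$. If $\lambda\in\Lambda_s^0$, the form $da(\lambda,\cdot)$ on $s$ has coefficients in $\mathcal D_{\sigma(s)}$.*

*Proof.* Let $\lambda\in\Lambda_s^0$. For each $v\in s$, write $\lambda=e(\ell_v)$, where $\ell_v$ is an integer combination of the $\Theta_i$, $i\in\sigma(v)$. Both $a(\lambda,v)+\ell_v$ and $\ell_v-\ell_w$ lie in $\mathcal D_{\sigma(s)}$. Fix $w\in s$. Then $a(\lambda,v)+\ell_w\in\mathcal D_{\sigma(s)}$ for every $v\in s$, and $\lambda$ acts by $e\big(\sum b_v(a(\lambda,v)+\ell_w)\big)$. Both assertions follow, using (1).

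A general $\lambda\in\Lambda_s$ acts through a continuous function on the connected set $s\times C$. A power of this function has the required form, so the function does too. ∎

**Lemma 2.** *There is a connection $\nabla^V=d+2\pi\mathrm iA$ on $V$ with*
$$\gamma^*\nabla^V=\nabla^V+2\pi\mathrm i\,\mu_\gamma\qquad(\gamma\in\Gamma),\tag{5}$$
*where, on each simplex $s$, $A$ and $\mu_\gamma$ are rational $1$-forms with coefficients in $\mathcal A_{\sigma(s)}$ and $\mathcal D_{\sigma(s)}$, respectively.*

*Proof.* Pullback by $\gamma$ replaces $A$ by $\gamma^{-1}(\gamma^*A)\gamma+da(\gamma,\cdot)$. Argue by induction on skeleta. By Lemma 1, $\Gamma_s$ acts affinely, through a finite group, on rational $1$-forms on $s$ with coefficients in $\mathcal A_{\sigma(s)}/\mathcal D_{\sigma(s)}$. The given boundary values are invariant.

For one $s$ in each orbit, extend these values and average. Transport the result over the orbit of $s$. On each simplex of the orbit, lift it to a form with coefficients in $\mathcal A$ and with the prescribed boundary values. ∎

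By (1), $\mu_\gamma$ is a scalar form on every block.

## 4. A multiple of $V$ comes from a bundle of finite rank

**Proposition 3.** *There are an integer $q>0$, a finite-rank Hermitian $\Gamma$-bundle $E$ on $X$, and an equivariant unitary isomorphism $E\otimes\mathcal M\cong V^{\oplus q}$.*

### 4.1. The Chern character

A *block bundle* on a $\Gamma$-subcomplex of $X$ is a Hermitian $\Gamma$-bundle, of finite rank or over $\mathcal M$, with orthogonal decompositions $E|_s=\bigoplus_CE_C$. We require that these decompositions refine on faces and are permuted by $\Gamma$ as those of $V$ are. We also require that $\Lambda_s$ acts on $E_C$ by the same scalars as on $V_C$. A *twisted connection* is a unitary connection that preserves the blocks and satisfies (5).

Let $\Gamma_{s,C}$ be the stabilizer of $(s,C)$. Let $F=F_{s,C}$ consist of the finite-order automorphisms of $V_C|_s$ of the form $\gamma e(h)$, with $\gamma\in\Gamma_{s,C}$ and $h$ rational affine. These are the torsion elements of a centre-by-finite group, so they form a group. By Lemma 1, $F$ is a central extension of the finite group $\Gamma_{s,C}/\Lambda_s$ by the roots of unity.

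An action of $\Gamma_{s,C}$ with the prescribed scalars is the same thing as an action of $F$ in which roots of unity act as themselves. If $\gamma e(h)\in F$, taking a power shows that $\mu_\gamma=-dh$ on the block. So, for $\gamma\in\Gamma_{s,C}$, condition (5) on $E_C$ just says that the connection is $F$-invariant. Twisted connections therefore exist, by extension and averaging over successive simplices.

Let $R(F)$ be the integer span of the finitely many irreducible characters of $F$ in which roots of unity act as themselves. Then $R(F)_{\mathbb C}$ consists of the class functions with $\omega(\zeta x)=\zeta\omega(x)$. By character orthogonality:

- $R(F)_{\mathbb R}$ is defined by $\omega(x^{-1})=\overline{\omega(x)}$;
- $R(F)_{\mathbb Q}$ consists of the functions with cyclotomic values such that $\omega(x^u)$ is the Galois conjugate of $\omega(x)$ under $u$, for all $u\in\hat{\mathbb Z}^\times$.

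Define a $\mathbb Z/2$-graded complex $\mathcal C_{\mathbb R}$, with differential $d$. Its elements are families of smooth $R(F_{s,C})_{\mathbb R}$-valued forms $\omega_{s,C}$ on the simplices, subject to
$$\omega_{s,C}(x)|_{s'}=\sum_{C'\to C,\ xC'=C'}\omega_{s',C'}(x),\tag{6}$$
$$\gamma^*\omega_{\gamma s,\gamma C}(\gamma x\gamma^{-1})=\exp(d\mu_\gamma|_C)\,\omega_{s,C}(x).\tag{7}$$
The sum in (6) runs over the blocks of $s'$ that refine $C$ and are fixed by $x$. Define $\mathcal C_{\mathbb Q}$ in the same way, using rational forms with values in $R(F)_{\mathbb Q}$.

Restriction to a skeleton is surjective. For $\mathbb K=\mathbb Q$ or $\mathbb R$, integration over simplices gives
$$H\,\mathcal C_{\mathbb K}(X^j,X^{j-1})=\bigoplus_{[(s,C)],\ \dim s=j}R(F_{s,C})_{\mathbb K},\quad\text{in parity }j.\tag{8}$$
The sum is over $\Gamma$-orbits and is finite. By induction on skeleta, $H\mathcal C_{\mathbb Q}\otimes\mathbb R=H\mathcal C_{\mathbb R}$. We call the classes in $H\mathcal C_{\mathbb Q}$ *rational*.

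A twisted connection defines a cocycle
$$\operatorname{ch}(E)_{s,C}(x)=\operatorname{tr}_{E_C}\big(x\exp(\nabla^2/2\pi\mathrm i)\big).$$
The usual transgression forms satisfy (6) and (7), so its class does not depend on the connection.

The cocycle $\operatorname{ch}(V)$ lies in $\mathcal C_{\mathbb Q}$. At $x=1$ it equals $\operatorname{tr}(p_C\exp dA)$, which is rational by (3). At a nonscalar $x=\gamma e(h)$ it vanishes, because $\gamma\notin\langle\beta(s)\rangle$, while all the other factors lie in the von Neumann algebra of that group. This also shows that every irreducible character in $R(F)$ occurs in $V_C$ with positive rational multiplicity.

### 4.2. Bundles of finite rank have rational classes

**Lemma 4.** *If $E$ is a finite-rank block bundle on a skeleton of $X$, then $[\operatorname{ch}E]$ is rational.*

*Proof.* We use a splitting principle. The space $U(r)/N(T^r)$ of unordered orthogonal splittings of $\mathbb C^r$ into lines has the rational homology of a point.

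*The splitting spaces.* A *node* is a triple $n=(s,C,Z)$, where $Z\subset F_{s,C}$ is generated by the roots of unity and one element $x$. For a face $s'\subseteq s$, the group $Z$ permutes the blocks of $s'$ refining $C$.

For an orbit $O=\{x^jC'\}$, let $E_O$ be the sum of its blocks. Let $Z_O^*$ be generated by the roots of unity and the operator acting on $E_{x^jC'}$ by $e(j/|O|)$. Modulo scalars, $Z_O^*$ is cyclic of order $|O|$, and it permutes the $Z$-eigenspaces of $E_O$ freely.

Let $Y_{n,s'}\to s'$ be the bundle of unordered orthogonal splittings of $E_C$ into $Z$-invariant lines such that each line lies in some $E_O$, and $Z_O^*$ permutes the lines in $E_O$. Its fibre is a product of spaces $U(r)/N(T^r)$, so it is rationally acyclic. For $s''\subset s'$ we have $Y_{n,s''}\subset Y_{n,s'}$.

Let $S_n$ be the homotopy colimit of these spaces, in the following model. It has one cell $\Delta^p\times\Delta^l$ for each chain $s_0\subsetneq\dots\subsetneq s_p\subseteq s$ and each smooth singular $l$-simplex of $Y_{n,s_0}$ whose projection to $s_0$ is rational affine. Let $S_{n,s'}$ be the subcomplex where $s_p\subseteq s'$, and let $\partial S_n$ be the union of these subcomplexes over proper faces.

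The $S_{n,s'}$ are rationally acyclic and intersect as the faces do. Thus
$$(S_n,\partial S_n)\to(s,\partial s)$$
is a rational homology equivalence. If $x$ fixes a block $C'$ of $s'$, restricting splittings to $E_{C'}$ maps $S_{n,s'}$ to the complex of the corresponding node of $s'$.

Define $\mathcal C'_{\mathbb K}$ by the same rules as $\mathcal C_{\mathbb K}$, but with $\omega_{s,C}(x)$ a form on the complex $S_n$ of the node generated by $x$. Rule (6) is now imposed on $S_{n,s'}$. Filter by $\dim s$. Finite group invariants and Galois descent are exact, so pullback $\mathcal C_{\mathbb K}\to\mathcal C'_{\mathbb K}$ is a quasi-isomorphism for both fields. It remains to represent the pulled-back class in $\mathcal C'_{\mathbb Q}$.

*Connections on the lines.* Over each cell of $S_n$, the bundle $E_C$ splits into lines. There are three kinds of identification between these lines:

- a line in a fixed block of a proper face is a line for a node of that face;
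- over a cell with last face $s_p$, the groups $Z_O^*$ of $s_p$ permute the lines;
- $\Gamma$ permutes nodes, cells and lines.

We choose connections on the lines that respect the first two kinds and satisfy (5) for the third. A symmetry carrying a line over a cell to itself is a finite-order operator times a scalar $e(h)$. It therefore acts by a root of unity times $e(h)$. The corresponding form $\mu$ is $dh$, so such a symmetry imposes no condition on the connection.

At vertices these symmetries act by roots of unity. We can therefore choose, compatibly, a unit vector up to roots of unity in every line over every vertex. Call a connection *rational* if parallel transport along edges preserves these choices and its curvature, divided by $2\pi\mathrm i$, is a rational form. Adding $2\pi\mathrm i\mu_\gamma$ preserves this property.

A rational connection extends from the boundary of any cell. This is clear for an edge. For a $2$-cell, the boundary holonomy is a root of unity, so we can choose a rational curvature form with the required integral. For a higher cell, the boundary curvature is exact, and hence extends to a closed rational form. In the last two cases, the relative Poincaré lemma gives a connection with the chosen curvature and boundary values.

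Induct on $\dim s$, and then on the dimension of cells, treating one line in each equivalence class. This gives compatible rational connections on all the lines.

Their sum has its Chern form in $\mathcal C'_{\mathbb Q}$. To check (6), note that an orbit with $|O|>1$ contributes zero: conjugation by a generator of $Z_O^*$ preserves the connection and multiplies $x$ by a nontrivial root of unity. The pullback of the original twisted connection has the same symmetries. So the transgression along the straight path between the two connections lies in $\mathcal C'_{\mathbb R}$. ∎

### 4.3. Proof of Proposition 3

We pass to direct-sum multiples finitely many times, always writing $q$ for the current multiple.

*Step 1: a finite-rank block bundle with $[\operatorname{ch}E]=q[\operatorname{ch}V]$.* On vertices, clear denominators in the multiplicities of $V$. Suppose $E$ has been constructed on $X^{j-1}$, and let $(s,C)$ represent an orbit with $\dim s=j$.

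On $\partial s$, the class of $\operatorname{ch}(E_C)$ is the restriction of $q\operatorname{ch}(V_C)$. Each multiplicity bundle of the $F$-bundle $E_C$ therefore has constant positive rank and zero reduced Chern character. Since $\partial s$ is a sphere, a multiple of it is trivial. We may thus extend $E$ over $X^j$.

By Lemma 4, the difference $[\operatorname{ch}E]-q[\operatorname{ch}V]$ is rational. It vanishes on $X^{j-1}$. By (8), it is zero if $j$ is odd, and it comes from $\bigoplus R(F)_{\mathbb Q}$ if $j$ is even.

In the even case, pass to a multiple for which it comes from $\bigoplus R(F)$. Change the extensions of the multiplicity bundles by elements of $\pi_{j-1}U=\mathbb Z$. By Bott periodicity, these changes realize all of $\bigoplus R(F)$, so we can cancel the difference.

*Step 2: the isomorphism.* Choose a twisted connection on $E$, and write $\operatorname{ch}E-q\operatorname{ch}V=d\alpha$. We construct, on successive skeleta, a unitary block isomorphism $\phi:V^{\oplus q}\to E\otimes\mathcal M$ such that $\operatorname{cs}(\phi)-\alpha$ is exact. Here $\operatorname{cs}(\phi)$ is the transgression between the two connections.

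We use the following facts about II$_1$ factors; see [AAS]. Projective modules are classified by their dimension. The stable unitary group has zero homotopy groups in even degrees. In odd degrees its homotopy groups are identified with $\mathbb R$ by the odd Chern character.

On vertices, the characters agree, so $\phi$ exists. Suppose $\phi$ is given on $X^{j-1}$. For each multiplicity bundle over a $j$-simplex $s$, the stable obstruction to extending $\phi$ is zero if $j$ is odd. If $j$ is even, it is, up to sign, the corresponding component of
$$\int_s(\operatorname{ch}E-q\operatorname{ch}V)-\int_{\partial s}\operatorname{cs}(\phi)=\int_{\partial s}(\alpha-\operatorname{cs}(\phi))=0.$$
Hence a multiple of $\phi$ extends.

If $j$ is even, (8) shows that $\operatorname{cs}(\phi)-\alpha$ remains exact. If $j$ is odd, its class comes from $\bigoplus R(F)_{\mathbb R}$. After passing to a multiple, we cancel it by composing $\phi$ with automorphisms of the multiplicity bundles that are the identity on $\partial s$ and represent suitable elements of the $j$-th stable homotopy group. ∎

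## 5. Proof of Theorem C

### 5.1. Index theory

Consider an $\mathcal M$-bundle on $W$ with a unitary connection $\nabla$, with all data of product form near $N$. Let $B$ be the twisted odd signature operator on $N$. It is unitarily equivalent to a direct summand of $D=d_\nabla+d_\nabla^*$. Put
$$\mathcal I(\nabla)=\int_W\mathcal L(\nabla)-\eta_{\operatorname{tr}}(B),$$
where $\mathcal L(\nabla)$ is the local index form of the twisted signature operator. We use three standard facts [APS, CG2, CP, AAS].

- **(I1)** For the flat regular bundle, $\mathcal I=\operatorname{sign}(W)-\rho^{(2)}(N)$.
- **(I2)** If the bundle and connection are obtained from finite-rank ones by tensoring with $\mathcal M$, and $B$ is invertible, then $\mathcal I\in\mathbb Z$.
- **(I3)** Along a path of connections, $\mathcal I-\dim_{\mathcal M}\ker B$ changes by minus twice the spectral flow.

By (I3), $\mathcal I$ is constant while $B$ is invertible. Also, if $\|B_1-B_0\|<\lambda$, then $|\mathcal I_1-\mathcal I_0|$ is at most four times the dimension of the spectral subspace of $B_0$ for $[-\lambda,\lambda]$.

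For $R\ge2$, give $N$ the metric
$$g_R=g+R^2\sum_a dh_a^2,$$
and extend it over $W$. Then $|dh_a|\le1/R$. Below, the constants implicit in $\lesssim$ and $O(\cdot)$ do not depend on $R$ or $t$.

Choose a compactly supported smooth $\kappa\ge0$ on $\tilde W$, constant in the normal direction near the boundary, with $\sum_\gamma\kappa(\gamma x)=1$. For a Hermitian $\Gamma$-bundle on $X$ with any unitary connection $\nabla$, set
$$\bar\nabla=\sum_\gamma\kappa(\gamma x)\,f^*\gamma^*\nabla.$$
This connection is $\Gamma$-invariant, so it descends to $W$. On $N$, each term of its curvature contains a factor $dh_a$, so the curvature is $O(1/R)$.

Let $\bar\nabla_t$ be obtained in this way from the trivial connection on $V_t$. Its curvature on $N$ is $O(t/R)$. By the cocycle identity, multiplication by $e\big(t\sum_\gamma\kappa(\gamma x)a(\gamma,f(x))\big)$ identifies $f^*V_t$ equivariantly with $f^*V_0$. Under this identification, the corresponding operators satisfy
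$$\|D_t-D_0\|\lesssim t.\tag{9}$$

### 5.2. Two spectral estimates

For $x\in P_v\cap\tilde N$, let $u_v(x)$ be the action of $g_{i(v)}$ on the fibre over $f(x)$.

**Lemma 5.** *If the curvature of $\bar\nabla$ on $(N,g_R)$ is bounded by $K$, then*
$$\|(u_v-1)\chi_v\omega\|^2\lesssim\|D\omega\|^2+(K+R^{-2})\|\omega\|^2.$$
*The left side is computed on $(P_v\cap\tilde N)/\langle\sigma(v)\rangle$, a finite covering of an open subset of $N$.*

*Proof.* On this covering, $\varphi_{i(v)}$ is a circle action. Let $T_\theta$, $0\le\theta\le1$, be pullback by the flow combined with parallel transport. Let $\iota$ be contraction with its generator. By (2), these operators are bounded uniformly in $R$, and $T_1=u:=u_v$.

Write $d=d_{\bar\nabla}$. The curvature bound gives $[d,T_\theta]=O(K)$ and $\bar\nabla u=O(K)$. Set $H=\int_0^1T_\theta\iota\,d\theta$. Then $H$ commutes with $u$, and Cartan's formula gives
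$$u-1=dH+Hd+O(K).$$
Apply this to a compactly supported form $\psi$, and pair with $(u-1)\psi$:
$$\|(u-1)\psi\|^2=\langle H(u-1)^*\psi,d^*\psi\rangle+\langle Hd\psi,(u-1)\psi\rangle+O(K)\|\psi\|^2.$$
Since $u$ is unitary, $\|(u-1)^*\psi\|=\|(u-1)\psi\|$. Therefore
$$\|(u-1)\psi\|^2\lesssim\|d\psi\|^2+\|d^*\psi\|^2+K\|\psi\|^2\lesssim\|D\psi\|^2+K\|\psi\|^2.$$
Take $\psi=\chi_v\omega$, and use $|d\chi_v|\lesssim1/R$. ∎

**Lemma 6.** *Fix $c_1>0$. Let $\mathcal H_R$ be the spectral subspace of $D_0$ on $(N,g_R)$ for $[-c_1/R,c_1/R]$. Then*
$$\dim_{\mathcal M}\mathcal H_R\lesssim R^{-1/2}(\log R)^{\dim N}.$$

*Proof.* Let $\omega\in\mathcal H_R$. The metric $g_R$ is obtained from $g$ by lengthening product collars, so its curvature is uniformly bounded. Bochner's formula gives
$$\|\nabla\omega\|\lesssim\|\omega\|.\tag{10}$$

On the $a$-th collar, let $t_a$ be arclength across the collar, and let $\ell_a\lesssim R$ be the distance to its ends. There $D_0^2$ is $-\partial_{t_a}^2$ plus a nonnegative tangential operator. Since $\ell_a$ vanishes at the ends,
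$$\|\ell_a\partial_{t_a}\omega\|\le\|D_0(\ell_a\omega)\|+\|\omega\|\lesssim R\|D_0\omega\|+\|\omega\|\lesssim\|\omega\|.\tag{11}$$

Cover $N$ by finitely many coordinate cubes, independent of $R$ and adapted to the collars. Choose them so small that each lifts to a set on which some $\chi_v$ is bounded below. Use this lift to trivialize the flat bundle. In the coordinates $t_a$, the cubes become boxes with sides $O(R)$, with uniformly controlled metric coefficients and Christoffel symbols.

Fix a small $\delta>0$. Divide each stretched side into $O_\delta(\log R)$ intervals, each of length at most $\delta$ times the minimum of $\ell_a$ on it. Divide the other sides into intervals of length at most $\delta$. This gives $O_\delta((\log R)^{\dim N})$ boxes $Q$. Let $\omega_Q$ be the mean of $\omega$ on $Q$. The Poincaré inequality, (10) and (11) give
$$\sum_Q\|\omega-\omega_Q\|_{L^2(Q)}^2\lesssim\delta^2\|\omega\|^2.$$

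On $Q$, the operator $u_v$ is the constant $g_{i(v)}$. Let $p_Q$ be its spectral projection for $\{z:|z-1|\le R^{-1/2}\}$. Then $\operatorname{tr}p_Q\le R^{-1/2}$. Lemma 5, with $K=0$, gives
$$\sum_Q\|(1-p_Q)\omega\|_{L^2(Q)}^2\lesssim R^{-1}\|\omega\|^2.$$
For small fixed $\delta$ and large $R$, the bounded $\mathcal M$-linear map $\omega\mapsto(p_Q\omega_Q)_Q$ is therefore injective on $\mathcal H_R$. Comparing dimensions proves the lemma. ∎

### 5.3. Conclusion

Combine (4) with Lemma 5 and sum over representatives of the vertex orbits:
$$t^2\|\omega\|^2\lesssim\|D_t\omega\|^2+(t/R+R^{-2})\|\omega\|^2.$$
Hence there is $c_0$ such that $D_t$ is invertible for $c_0/R\le t\le1$. On this interval $\mathcal I(\bar\nabla_t)$ is constant. On $[0,c_0/R]$, use (9), (I3) and Lemma 6. We obtain
$$\mathcal I(\bar\nabla_1)-\mathcal I(\bar\nabla_0)\longrightarrow0\qquad(R\to\infty).\tag{12}$$

Take $E$ and $q$ from Proposition 3. They do not depend on $R$. On $V^{\oplus q}\cong E\otimes\mathcal M$, join the trivial connection by a straight path to one that comes from $E$. The averaged connections have curvature $O(1/R)$ on $N$, and (4) holds with $t=1$. By Lemma 5, their boundary operators are all invertible for large $R$. Thus (I2) and (I3) give
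$$q\,\mathcal I(\bar\nabla_1)\in\mathbb Z.$$
By (I1) and (12), the number $\operatorname{sign}(W)-\rho^{(2)}(N)$ lies in the closed set $\frac1q\mathbb Z$. This proves Theorem C. ∎

## 6. Collapsed manifolds

We use the structure theorem of Cheeger, Fukaya and Gromov, in the form given by their construction on the frame bundle [CFG]; see also [HRW, §2.1].

Let $M^n$ be complete with $|\sec|\le1$. There is a uniformly equivalent metric with bounded curvature and curvature derivatives. There is also a locally finite cover by relatively compact connected open sets $\Omega_a$, each carrying a locally constant sheaf $\mathfrak n_a$ of nilpotent Lie algebras of Killing fields for this metric. These have the following properties.

- **(N1)** Each intersection $\Omega_a\cap\Omega_b$ is invariant under both sheaves, and on it one sheaf contains the other.
- **(N2)** On the frame bundle, the orbits of $\mathfrak n_a$ are the fibres of a fibration by compact nilmanifolds $\Lambda\backslash G$ with left-invariant metrics. The centre of $\Lambda$ gives local sections with $1$-periodic flows, which span the centre $\mathfrak z_a$ of $\mathfrak n_a$.
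- **(N3)** Each point lies in some $\Omega_a$ whose fibres through frames at that point have bounded intrinsic diameter, bounded second fundamental form, and normal injectivity radius bounded below.

All the bounds depend only on $n$. In the setting of Theorem A or B, call $a$ *essential* if one of the periodic flows in $\mathfrak z_a$ has orbits of infinite order in $\Gamma$.

**Lemma 7.** *In Theorem A, the essential sets $\Omega_a$ cover the complement of a compact set. In Theorem B, they cover $(N,g_j)$ for large $j$.*

*Proof.* The covering has bounded geometry for the new metric too, and so does its frame bundle. First, a nontrivial $\gamma\in\Gamma$ with sufficiently small displacement has infinite order. Otherwise its order is bounded, it has an orbit of small diameter, and it fixes the centre of mass of that orbit. This contradicts freeness of the action.

Now take a fibre $\Lambda\backslash G$ as in (N3). A short geodesic loop in it has bounded geodesic curvature in the frame bundle. Its lift to the $\Gamma$-covering cannot close up, since the injectivity radius there is bounded below. Thus every sufficiently short nontrivial element of $\Lambda$ has infinite order in $\Gamma$.

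The volumes of balls of any fixed radius tend to zero, at infinity in Theorem A and as $j\to\infty$ in Theorem B. By (N3), so do the volumes of these fibres. The fibres have bounded curvature, so $\Lambda$ contains nontrivial elements whose lengths tend to zero.

The scalar curvature of $G$ is $-\frac14\sum\|[e_i,e_j]\|^2$ in an orthonormal basis. Its structure constants are therefore bounded. The diameter bound gives generators $y$ of $\Lambda$ of bounded length, so $\|\operatorname{Ad}y\|$ is bounded. Taking a commutator with such a generator multiplies length by at most $1+\|\operatorname{Ad}y\|$. After at most $\dim G$ commutators, we reach a nontrivial central element that is still short. ∎

**Constructing the circle system.** Use only essential charts. Choose functions $\varrho_a\ge0$, compactly supported in $\Omega_a$, such that every $\varrho_b$ is $\mathfrak n_a$-invariant near $\operatorname{supp}\varrho_a$. Their sum should be $1$ outside a compact set in Theorem A, and everywhere in Theorem B.

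To obtain them, start with any partition of unity. Apply the operators $(1-\psi_a)+\psi_a\operatorname{Av}_a$ in order of increasing $\dim\mathfrak n_a$. Here $\operatorname{Av}_a$ averages over orbits, and $\psi_a$ is an $\mathfrak n_a$-invariant cutoff. By (N1), later operators preserve the invariance already obtained and keep supports in their charts. Choose the cutoffs in the opposite order, each equal to $1$ near the final support of $\varrho_a$.

For a point $x$, let $\mathfrak a(x)=\{a:x\in\operatorname{supp}\varrho_a\}$. By (N1), the centres $\mathfrak z_a$, $a\in\mathfrak a(x)$, commute. Their joint orbit through $x$ is compact, and they generate a torus action on a finite covering of a thin tube $P$ around it. Choose $P$ disjoint from the supports of the other $\varrho_b$, and contained in $\{\varrho_a>0\}$ for one $a\in\mathfrak a(x)$.

For this $a$, choose a periodic field in $\mathfrak z_a$ whose orbits have infinite order. On a component $U$ of the preimage of $P$, the field has finitely many branches. All of them represent the same element of $\Gamma$. Their sum is single-valued, and its time-one map is a positive power of that element. Take all $\Gamma$-translates of $U$ with this field. For $r$, take a bump function of the distance to the central orbit, greater than $3$ on that orbit.

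If a second tube $P'$, with chosen index $a'$, meets $P$, then $a'\in\mathfrak a(x)$. Its flow therefore preserves $P\cap P'$ and $r$, and commutes with the flow of $P$. Its time-one map consequently preserves any lift $U$ that it meets, together with the Killing field on $U$.

Finitely many tubes thus give an essential circle system on $N$ in Theorem B. In Theorem A, they give one on each sufficiently high regular level set of the invariant proper function $\Phi=\sum_a a\,\varrho_a$, where the charts are numbered by positive integers.

**Proof of Theorem B.** Cheeger and Gromov proved that $\eta^{(2)}(N,g_j)\to0$ [CG1, CG2]. Hence $\lim\eta(N,g_j)=-\rho^{(2)}(N)$, which is rational by Theorem C. ∎

**Proof of Theorem A.** We may assume that $M$ is noncompact. Let $M_0=\{\Phi\le c\}$ for a large regular value $c$, and let $N=\partial M_0$. We prove
$$\int_ML=\operatorname{sign}(M_0)-\rho^{(2)}(N).\tag{13}$$
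This is the counterpart of the congruence in [BBI]. Together with Theorem C, it proves Theorem A.

For a regular value $c'>c$, the region $Y=\{c\le\Phi\le c'\}$ is covered by finitely many tubes. Every intersection of these tubes with $Y$ has a finite covering with a circle action whose orbits represent an element $\gamma$ of infinite order. On its chain complex with von Neumann coefficients, $1-\gamma$ is both null-homotopic and an isomorphism up to dimension zero. Its $L^2$-Betti numbers therefore vanish. By Mayer–Vietoris, so do those of $Y$.

By [CG1, CG2, CG3], there is an exhaustion by compact domains $M_j\supset M_0$ such that the $L^2$-Betti numbers of $\partial M_j$ tend to zero and
$$\int_ML=\lim_j\big(\operatorname{sign}(M_j)-\rho^{(2)}(\partial M_j)\big).$$
Put $Y_j=M_j\setminus\operatorname{int}M_0$. Choose $c'$ large, and apply Mayer–Vietoris to $Y$ cut along $\partial M_j$. This bounds the $L^2$-Betti numbers of $Y_j$ by those of $\partial M_j$. Hence $\operatorname{sign}^{(2)}(Y_j)\to0$.

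The ordinary and $L^2$ signature theorems for manifolds with boundary [APS, LS] give
$$\rho^{(2)}(\partial M_j)-\rho^{(2)}(N)=\operatorname{sign}(Y_j)-\operatorname{sign}^{(2)}(Y_j).$$
Novikov additivity now gives (13). ∎

## 7. Proof of Theorem D

We use projective bundles to generate the bordism ring, as in [K]. Let $\lambda\to B^{4k-4}$ be a Hermitian line bundle with connection and first Chern form $x$. Give the $\mathbb{CP}^2$-bundle $\mathbb P(\lambda\oplus\mathbb C^2)$ the connection metric. For the direct sum of the vertical and horizontal connections, the fibre integral of $P$ is
$$\sum_jx^jq_j(B),$$
where the $q_j$ are universal Pontryagin polynomials.

We claim that $q_j\ne0$ for some $j>0$. For $r\ge2$, consider the bordism class
$$z_r=\big[\mathbb P(\mathcal O(1)\oplus\mathbb C^2)\to\mathbb{CP}^{2r-2}\big]-[\mathbb{CP}^2\times\mathbb{CP}^{2r-2}].$$
Its signature is zero. Its Milnor number is the coefficient of $x^{2r-2}$ in
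$$\sum\operatorname{Res}_y\frac{(y+x)^{2r}+2y^{2r}}{y^2(y+x)}=(2r+1)x^{2r-2}.$$
By Thom's theorem, $\mathbb{CP}^2$ and the $z_r$ generate the rational oriented bordism ring. If all $q_j$ with $j>0$ vanished, then $P$ would vanish on every multiple of every $z_r$. It would then be proportional to the signature. This proves the claim.

Choose such a $j$, and a product $Y$ of complex projective spaces, of dimension $4k-4-2j$, with $q_j[Y]\ne0$. Let $\Sigma$ be a complete hyperbolic once-punctured torus of finite area. Let $\omega$ be a compactly supported $2$-form on $\Sigma$ with integral $1$. Put
$$B=\Sigma\times(S^2)^{j-1}\times Y.$$
Since $\omega$ is exact, one fixed line bundle on $B$ has, for every $t\in\mathbb R$, a connection with
$$x=t\omega+\omega_1+\dots+\omega_{j-1},$$
where the $\omega_l$ are the area forms of the spheres, normalized to have integral $1$. Let $M$ be the associated projective bundle. Its fundamental group is $\pi_1\Sigma$. Each connection metric is complete, has finite volume, and lifts to a metric of bounded geometry on the universal cover.

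Over the cusp, $M$ is locally the Riemannian product of $\Sigma$ and a manifold of dimension $4k-2$. The transgression from the direct-sum connection to the Levi-Civita connection is locally pulled back from that second factor. It has degree $4k-1$, so it vanishes over the cusp. Stokes' theorem gives
$$\int_MP=j!\,q_j[Y]\,t.$$
This takes every real value. ∎
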